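\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\hSk}{\widehat{\operatorname{Sk}}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cas}{\operatorname{Cas}}
\newcommand{\sgn}{\operatorname{sign}}

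\begin{document}

\title{The skein valued Gopakumar--Vafa formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the open Gopakumar--Vafa formula predicted by Ooguri and Vafa, in all genera, for the skein valued count of holomorphic curves ending on any Maslov zero Lagrangian brane in a Calabi--Yau 3-fold. Up to any given area, the count is generated by multiple covers of finitely many basic curves, each of multiplicity $\pm1$. In particular its coefficients are rational in $q^{1/2}$. If the Lagrangian is a union of solid tori, its Labastida--Mari\~no--Ooguri--Vafa invariants are integers, and almost all vanish in each homology class. The proof uses wall-crossing to reduce every curve to the one leg topological vertex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Gopakumar--Vafa formula \cite{GV} writes the closed Gromov--Witten partition function of a Calabi--Yau 3-fold as a product of powers of universal series. The exponents are integers, by Ionel and Parker \cite{IP}, and finitely many are nonzero in each homology class, by Doan, Ionel, and Walpuski \cite{DIW}. String theory predicts the same structure for curves with boundary on a Lagrangian $L$ \cite{OV,LMV}. Written in the HOMFLYPT skein, as in \cite{Nak}, the universal series is
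\begin{equation}\label{eq:basic}
\Psi \ = \ \exp\Big(\pm\sum_{d\ge1}\frac{w^d}{d}\,[d]^{2g-2+h}\prod_{i=1}^h\epsilon(K_i)^d\,\sP_d(K_i)\Big),
\qquad [d]=q^{d/2}-q^{-d/2}.
\end{equation}
Here $K_1\cup\dots\cup K_h$ is a framed oriented link in $L$, and $\sP_d(K_i)$ is the $d^{\rm th}$ power sum in the skein algebra of a solid torus around $K_i$. The sign $\epsilon(K_i)$ compares the framing with the spin structure of $L$: it is $1$ on the planar unknot and changes with each twist.

By a \emph{basic curve} we mean the data in \eqref{eq:basic}: a genus $g\ge0$, a possibly empty link, a sign, and a weight $w=a^jQ^\beta$, where $j\in\Z$ and $\beta$ is a relative homology class of positive area. A \emph{configuration} $\cS$ is a finite set of basic curves with disjoint boundaries, which may be knotted and linked. Its series $\Psi(\cS)$ is obtained by inserting \eqref{eq:basic} along each of them.

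Let $X$ be a symplectic Calabi--Yau 3-fold and $L\subset X$ an oriented spin Lagrangian of Maslov class zero, equipped with a vector field and 4-chain as in \cite{SoB}. We take $(X,L)$ closed, or convex at infinity so that compact curves of bounded area stay in a compact set. Ekholm and Shende \cite{SoB,ghost,bare} define a count $\sZ_{X,L}$ of possibly disconnected curves, in which a curve in class $\beta$ contributes a multiple of $Q^\beta a^j z^{-\chi}$ times the skein class of its boundary, with $z=q^{1/2}-q^{-1/2}$. A priori the multiplicities are rational, and infinitely many Euler characteristics $\chi$ occur in each class. Our main result is:

\begin{theorem}\label{main}
For every $E>0$ there is a finite configuration $\cS$ in $L$ such that
\[
\sZ_{X,L}\ =\ \Psi(\cS)\qquad\text{modulo classes of area}>E.
\]
\end{theorem}

The configuration is not unique, and may depend on $E$. We use one variable $a$ for all of $L$. We do not rebuild the perturbation theory that defines $\sZ_{X,L}$. The properties of it that we take as given, including its locality in the target, are listed in Section \ref{strategy}.

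To extract numbers we need to take logarithms. The skein module of a handlebody $M$ is a tensor product of skeins of solid tori, and so carries a plethystic exponential $\Exp$; see Section \ref{normal form}. Let $\cI(M)$ be the $\Z[a^{\pm1},z^2]$-span of the elements $z^{h-2}K$, where $K$ is a link with $h\ge0$ components. These are the possible finite integer counts of connected curves. We call a series \emph{admissible} if it is $\Exp$ of a series with coefficients in $\cI(M)$. By skein theory, we show:

\begin{proposition}\label{algebra}
A series in the skein of a handlebody is admissible if and only if, to every order, it is the series of a configuration. In particular, embeddings of handlebodies that respect orientations and spin structures preserve admissibility.
\end{proposition}

This is the algebraic tool in the proof of Theorem \ref{main}. Together, the two statements give:

\begin{corollary}\label{LMOV}
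Each coefficient of $\sZ_{X,L}$ is a finite combination of links over $\Q(q^{1/2})[a^{\pm1}]$. If $L$ is a handlebody then $\sZ_{X,L}$ is admissible. In particular, if $L$ is a union of solid tori with framed cores $K_i$, then
\[
\sZ_{X,L}\ =\ \Exp\Big(\sum N_{\beta,g,j,\vec\lambda,\vec\mu}\;Q^\beta a^jz^{2g-2}\prod_i s_{\lambda_i}[V_{K_i}]\,s_{\mu_i}[V_{\overline{K}_i}]\Big),
\]
where the $N_{\beta,g,j,\vec\lambda,\vec\mu}$ are integers and finitely many are nonzero for each $\beta$. Here $\overline K$ is $K$ reversed, and $V_K$ is the alphabet with power sums $p_d[V_K]=\epsilon(K)^d[d]\,\sP_d(K)$. \qed
\end{corollary}

The last formula is the one conjectured in \cite{LMV}. It was known in geometries where the count can be computed. For link conormals it is a statement about colored HOMFLYPT polynomials, by \cite{colored}, due to Liu and Peng \cite{LP} and, with framings, to Liu, Peng, and Zhu \cite{LPZ}. For outer branes in toric 3-folds it is due to Yu \cite{Yu}. The description of counts by linked basic curves was developed in \cite{EKL,ELN,Nak}. For three toric branes in $\C^3$, Ekholm, Longhi, and Shende \cite{ELS} identified the count with the topological vertex, and Gupta and Longhi \cite{GL} found basic curves that generate it.

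Our geometric argument borrows clusters from \cite{IP} and compactness without genus bounds from \cite{DIW}. Those works rest on a computation of the multiple covers of a model curve of each genus. Boundaries allow us to do without one: the only open count we need is that of a single disk.

\section{Admissible series}

In this section and the next, coefficients lie in $\Q(q^{1/2})[a^{\pm1}]$ and 3-manifolds are oriented and spin. The skein relations are $K_+-K_-=zK_0$ and $z\bigcirc=a-a^{-1}$, and a positive curl is a factor $a$. Weights are monomials $a^jy^\alpha$ in formal variables $y$, of \emph{degree} $|\alpha|\ge1$. Statements with weights $a^jQ^\beta$ follow by specialization. We always work modulo some large degree, so that configurations are finite.

We use plethystic notation. The Adams operation $\psi_d$ raises $q^{1/2}$, $a$, and the $y$'s to the $d^{\rm th}$ power and sends $p_m$ to $p_{dm}$. We write $\Exp f=\exp\sum_d\psi_d(f)/d$, and $\Log$ for its inverse. Then \eqref{eq:basic} reads
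\[
\Psi=\Exp\big(\pm w\,z^{2g-2}\,V_{K_1}\cdots V_{K_h}\big).
\]

\subsection{A normal form}\label{normal form}
The skein of the solid torus is the polynomial algebra on knots $A_k$, $k\ne0$ \cite{Tur}. For $k>0$, $A_k$ is the closure of $\sigma_1\cdots\sigma_{k-1}$, and $A_{-k}$ is its reverse. The $A_k$ with $k>0$ generate the ring of symmetric functions, with Schur functions $\sW_\lambda$ and power sums $\sP_d$. In a neighborhood of a framed knot $K$ we have \cite{MM}
\begin{equation}\label{eq:Ak}
s_\lambda[V_K/z]=\epsilon(K)^{|\lambda|}\,\sW_\lambda(K),\qquad h_k[V_K]=\pm zA_k.
\end{equation}

A \emph{handlebody} is $M=F\times I$, or its interior, where $F$ is a compact oriented surface with no closed component. We allow $F$ to be disconnected or empty. When we stack links, the left factor is on top. Give the interior of $F$ a complete hyperbolic metric without cusps. For each primitive unoriented closed geodesic choose a framed oriented knot $\gamma$ lying over it, in its own layer $F\times I_\gamma$, with tubular neighborhood $T_\gamma$. The crossings of $\gamma$ and the order of the layers are arbitrary. We call these choices a \emph{normal form}. A link is \emph{standard} if it lies in $\bigcup T_\gamma$ and, up to framing, is a monomial in the $A_k$ in each $T_\gamma$.

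\begin{lemma}\label{basis}
$\quad$
\begin{itemize}
\item[$(a)$] Suppose a class $\mathcal K$ of links contains the standard links and is closed under isotopy, change of framing, and adding a split unknot. Suppose also that $K_+\in\mathcal K\Leftrightarrow K_-\in\mathcal K$ whenever $K_0\in\mathcal K$. Then $\mathcal K$ contains all links.
\item[$(b)$] Links that represent distinct multisets of nontrivial free homotopy classes are linearly independent. The standard links, with one framing each, form a basis of the skein module over $\Z[a^{\pm1},z,\bigcirc]$.
\item[$(c)$] Under the resulting identification $\Sk(M)=\bigotimes_\gamma\Sk(T_\gamma)$, the lattice $z^2\cI(M)$ is the ring of symmetric functions in all $V_\gamma$ and $V_{\bar\gamma}$ over $\Z[a^{\pm1},z^2]$.
\end{itemize}
\end{lemma}

\begin{proof}
For the solid torus, $(a)$ is Turaev's reduction \cite{Tur}. So $\mathcal K$ contains all links in $\bigcup T_\gamma$. Now induct on the number of crossings of a diagram on $F$. Smoothings lie in $\mathcal K$, so we may change crossings freely. We may therefore make the part of the diagram in a convex disk descending, discard its closed components, and replace its arcs by geodesic chords. This does not increase the number of crossings. Repeated straightening of this kind removes the contractible components and brings the others arbitrarily close to their closed geodesics \cite{HS,dGS}. With suitable crossings, the result is a diagram of a link in $\bigcup T_\gamma$.

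For $(b)$, Przytycki \cite{Prz} gives a basis with one link for each multiset of nontrivial free homotopy classes. Every link is reduced to this basis by the operations in $(a)$, so it is a basis over $\Z[a^{\pm1},z,\bigcirc]$. Modulo $z$, a link without contractible components is a power of $a$ times the basis element with the same multiset. Dividing a linear relation by the largest possible power of $z$ and reducing modulo $z$ gives the independence. Standard links represent each multiset once, and span by $(a)$.

Relations between the elements $z^{h-2}K$ given by the skein relations have coefficients in $\Z[a^{\pm1},z^2]$. So $(c)$ follows from $(a)$ and \eqref{eq:Ak}.
\end{proof}

The identification in $(c)$ gives $\Sk(M)$ a commutative product and Adams operations, and so defines admissibility. Until Proposition \ref{algebra} is proved, this notion depends on the normal form. We also let series depend on auxiliary alphabets $Y$, requiring that $\Log$ be an integral symmetric function of $Y$. This can be tested on $Y=y_1+\dots+y_r$ for all $r$, and it is preserved when $Y$ is replaced by a series over $z^2\cI$ without constant term.

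\subsection{Gluing}
Pair symmetric functions of $Y$ by $\langle p_\mu,p_\nu\rangle=\delta_{\mu\nu}\,|\mathrm{Aut}\,\mu|\prod_i\mu_i[\mu_i]^2$. The reproducing kernel is $\Exp(VY/z^2)$. The next lemma is a case of a result of Mellit \cite{Mel}; we include a short proof.

\begin{lemma}\label{gluing}
Let $G=\Exp(g/z^2)$ and $H=\Exp(h/z^2)$ be admissible, where $g$ has positive degree in $y$ and is polynomial in $Y_1,\dots,Y_r$ in each degree. Then their pairing $\langle G,H\rangle$ in $Y_1,\dots,Y_r$ is admissible.
\end{lemma}

\begin{proof}
By Wick's formula, $\log\langle G,H\rangle$ is a sum of weights $\mathrm{wt}(\Gamma)$ of connected labeled bipartite graphs. A vertex labeled $k$ carries a derivative at $Y=0$ of $\psi_k(g)/k[k]^2$ or $\psi_k(h)/k[k]^2$. An edge labeled $m$ carries $m[m]^2$ and differentiates both ends in $p_m$, so $m$ is divisible by the labels of its ends.

Root a spanning tree at a vertex with label $k$, and cancel the denominator of every other vertex against the edge leading to it. This shows that $[k]^2\mathrm{wt}(\Gamma)$ is polynomial in $z^2$. If the vertex labels are coprime, then so is $z^2\mathrm{wt}(\Gamma)$. If the first Betti number $b$ is positive, take the root on an edge outside the tree; then $\mathrm{wt}(\Gamma)$ itself is polynomial.

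Multiplying all labels by $e$ turns the weight into $e^{b-1}\psi_e\mathrm{wt}(\Gamma)$. Hence, with $\mu$ the M\"obius function,
\[
\Log\langle G,H\rangle=\sum_{\Gamma\ \mathrm{coprime}}\ \sum_{e\ge1}\ \frac{\psi_e\mathrm{wt}(\Gamma)}{e}\sum_{j\mid e}\mu(e/j)\,j^{b}.
\]
For $b=0$ only $e=1$ contributes. So $z^2\Log\langle G,H\rangle$ has coefficients in $\Q[z^2]$. They also lie in $\Z((q))$, since $z^2$ is a unit there and $\Exp$, $\Log$, and the pairing are defined over this ring. So they lie in $\Z[z^2]$.
\end{proof}

\subsection{Disks and standard configurations}
Put $\delta_\lambda=s_{\lambda^t}[1/z]$, and write
\[
\sD(K;w)=\Exp(-wV_K/z^2)=\sum_\lambda\big(-\epsilon(K)w\big)^{|\lambda|}\,\delta_\lambda\,\sW_\lambda(K)
\]
for the series of a disk. A twist multiplies $\sW_\lambda$ by $\prod_{\square\in\lambda}aq^{c(\square)}$, where $c$ is the content. It follows that $\sD(K;w)^{-1}=\sD(K';a^{-1}w)$, where $K'$ has one more twist than $K$.

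The signs $-\epsilon(K)$ may be ignored when proving identities. Indeed, $\prod_i(-\epsilon(K_i))$ is unchanged by crossing changes and smoothings. Multiplying each link by this number and sending $a$ to $-a$ is therefore an automorphism of the skein, and it multiplies $\sW_\lambda(K)$ by $(-\epsilon(K))^{|\lambda|}$.

Let $A,B$ be simple closed curves that meet once on a punctured torus, and let $A\#B$ be their oriented smoothing. If $A$ over $B$ is a positive crossing, the pentagon relation of Hu \cite{Hu} and Nakamura \cite{Nak} is
\begin{equation}\label{eq:pentagon}
\sD(A;x)\,\sD(B;y)\ =\ \sD(B;y)\,\sD(A\#B;xy)\,\sD(A;x).
\end{equation}
By \eqref{eq:pentagon} and its inverse, a crossing of either sign between two different disks can be changed at the cost of one new disk. Its boundary is the smoothing, and its weight is the product of the two weights, up to a power of $a$.

Call a configuration \emph{standard} if its total boundary is a standard link.

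\begin{lemma}\label{standard}
The series of a standard configuration is admissible. Conversely, every admissible series $\Exp f$ is that of a standard configuration, with weights in the ideal generated by the monomials $y^\alpha$ that occur in $f$. Its curves of lowest degree can be any standard curves whose linear terms sum to the lowest degree part of $f$.
\end{lemma}

\begin{proof}
The series of a standard configuration is the commutative product of those of its curves. So the converse follows from the first claim, degree by degree. For the first claim, we show that changing the framing and cabling along $A_k$, $k>0$, preserve admissible series in one alphabet $V$.

Mellit \cite{Mel} proves that the series in modified Macdonald polynomials
\[
\sum_\lambda\frac{\tilde H_\lambda[Y_1]\,\tilde H_\lambda[Y_2]\,\tilde H_\lambda[Y_3]}{\prod_{\square\in\lambda}(q^{\rm arm}-t^{{\rm leg}+1})(q^{{\rm arm}+1}-t^{\rm leg})}
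\]
equals $\Exp\big(f/(q-1)(1-t)\big)$, where $f$ has coefficients in $\Z[q,t]$. Put $t=q^{-1}$, $Y_3=1-u$, and $(Y_1,Y_2)=\mp(V,Y)$. The series becomes
\[
\sum_\lambda s_\lambda[V/z]\,s_\lambda[Y/z]\prod_{\square\in\lambda}\big(1-uq^{\pm c(\square)}\big).
\]
This is invariant under $q\mapsto q^{-1}$, so it is admissible. By Lemma \ref{gluing}, the operator $\Delta_u^\pm$ that multiplies $s_\lambda[V/z]$ by $\prod(1-uq^{\pm c})$ preserves admissibility. So does its inverse: since $\Delta^\pm_u\equiv1$ modulo $u$, it does not change the first nonintegral term of a $\Log$. Keeping the top power of $u$ gives the operator with eigenvalues $\prod(-q^{\pm c})$. By \eqref{eq:Ak} this is the change of framing, up to a power of $a$.

Now let the skein algebra of the boundary torus act. A disk on the longitude multiplies by an admissible series. On the meridian, $\sP_d$ acts on $\sW_\lambda$ by $(a^d-a^{-d})/[d]\pm a^{\pm d}[d]\sum q^{\pm dc}$, according to orientation \cite{MSam}. So a disk there acts by an admissible scalar times $\Delta^+_{ay}$ or $(\Delta^-_{y/a})^{-1}$. The knot $A_k$ lies on the torus, and is obtained from a meridian by smoothing with the longitude $k$ times. By \eqref{eq:pentagon}, a disk on $A_k$ is an iterated commutator of the two operators above, so it preserves admissibility. Applying several such disks to the empty link, we see that $\Exp(-V_{A_k}Y/z^2)$ is admissible. Lemma \ref{gluing} concludes.
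\end{proof}

\section{Crossing basic curves (proof of Proposition \ref{algebra})}

In this section we make any configuration standard by crossing changes. The pentagon relation covers two different disks, and we first derive from it a relation for a disk that crosses itself.

\subsection{A self-crossing}
Let $K_\pm$ be the two knots over the figure eight curve in a pair of pants. Let $K_0$ be their smoothing, which consists of two boundary parallel circles.

\begin{lemma}\label{self}
The series $\sD(K_+;y)$ equals that of a configuration consisting of a disk of weight $y$ with boundary isotopic to $K_-$, an annulus of weight $y$ with boundary isotopic to $K_0$, and disks of weights $y^2,y^3,\dots$.
\end{lemma}

\begin{proof}
We ignore the signs $-\epsilon$. Color strands by idempotents in the Hecke algebras $H_n$. These form a semisimple category whose simple objects are the partitions. Define a trace on positive permutation braids by $t(T_w)=z^{-n}\delta_{w,1}$. Then $t(\mathrm{id}_\lambda)=\delta_\lambda$ \cite{Jones}, and $T_w$ is dual to $z^nT_{w^{-1}}$. For objects $P,P'$ put $\Cas(P,P')=\sum f\otimes f^\vee$, where $f$ runs over a basis of $\Hom(P,P')$ and $f^\vee$ over the dual basis of $\Hom(P',P)$. As in Turaev--Viro theory, semisimplicity gives
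\begin{equation}\label{eq:contract}
\sum_\lambda\delta_\lambda\sum_{f\colon\lambda\to P}ff^\vee=\mathrm{id}_P,\qquad
\sum_\lambda\delta_\lambda\sum_{\substack{f\colon P\to\lambda\\ g\colon\lambda\to P'}}gf\otimes f^\vee g^\vee=\Cas(P,P').
\end{equation}
We also have
\begin{multline}\label{eq:mackey}
\Cas(P_1\otimes P_2,\,P_1'\otimes P_2')=\sum_{(\lambda_{ij})}\prod_{i,j}\delta_{\lambda_{ij}}\sum_{f_i,g_j}
\big[(g_1\otimes g_2)(1\otimes\sigma\otimes1)(f_1\otimes f_2)\big]\\
\otimes\big[(f_1^\vee\otimes f_2^\vee)(1\otimes\sigma\otimes1)(g_1^\vee\otimes g_2^\vee)\big],
\end{multline}
where $f_i\colon P_i\to\lambda_{i1}\otimes\lambda_{i2}$, $g_j\colon\lambda_{1j}\otimes\lambda_{2j}\to P'_j$, and $\sigma$ is the positive crossing. Indeed, these crossings are the minimal representatives of the double cosets of the two Young subgroups, so the first brackets form a basis by Mackey's theorem. Since $T_w$ is dual to $z^nT_{w^{-1}}$, the second brackets pair with them diagonally, with values $\prod\delta_{\lambda_{ij}}^{-1}$.

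A morphism $P\otimes P'\to P'\otimes P$ has two closures. In the punctured torus, join each output to the input of the same color. In the pair of pants, join the output $P$ to the input $P'$ through $f$, join the output $P'$ to the input $P$ through $f^\vee$, and sum over $\Cas(P,P')$. Both closures factor through the quotient of $H_{m+n}$ in which elements of $H_m\otimes H_n$ slide from outputs to inputs. The first is injective on this quotient. Indeed, specializing to $q=1$ bounds the dimension of the quotient by the number of multisets of cyclic words with $m$ letters $A$ and $n$ letters $B$ in all, and by Lemma \ref{basis}$(b)$ the image has at least this dimension. So \eqref{eq:pentagon} remains true if we replace the first closure by the second.

Do this, and rename $xy$ as $y$. The left side becomes $\sD(K_+;y)$, since $\Cas(\lambda,\mu)$ is $\delta_\lambda^{-1}\,\mathrm{id}\otimes\mathrm{id}$ for $\lambda=\mu$ and zero otherwise. On the right, color $A$, $A\#B$, $B$ by $\lambda$, $\nu$, $\mu$. We get the case $k=1$ of
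\[
G_k=\sum_{\lambda,\nu,\mu}\delta_\lambda\delta_\nu\delta_\mu\;y^{k|\lambda|+|\nu|}\;\Gamma_k(\lambda,\nu,\mu).
\]
Here $\Gamma_k$ is an embedded ribbon graph with two coupons $f$ and $f^\vee$, summed over $\Cas(\lambda\otimes\nu,\nu\otimes\mu)$. An edge $\lambda$ runs from $f^\vee$ to $f$, an edge $\mu$ runs from $f$ to $f^\vee$, and each coupon has a loop $\nu$.

Expand the coupons by \eqref{eq:mackey}, with vertices
\[
\lambda\to\lambda'\otimes\pi,\qquad\nu\to\nu'\otimes\mu',\qquad\lambda'\otimes\nu'\to\nu,\qquad\pi\otimes\mu'\to\mu.
\]
Sum over $\lambda$ and $\mu$ by the first formula of \eqref{eq:contract}, and over $\nu$ by the second. The strand $\pi$ closes up to a knot. The other strands form a graph $\Gamma_{k+1}(\lambda',\nu',\mu')$ of the same kind. The exponent of $y$ is $k|\pi|+(k+1)|\lambda'|+|\nu'|$. Thus $G_k$ is $G_{k+1}$ together with a disk of weight $y^k$.

Modulo $y^k$, only $\lambda=\mu=\emptyset$ contributes to $G_k$. This leaves $\sum y^{|\nu|}\sW_\nu\otimes\sW_\nu$, the series of an annulus, on the two loops. The loops form $K_0$ at every stage. The first disk is what remains of $\Gamma_1$ when $\nu=\emptyset$, so its boundary is $K_-$.
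\end{proof}

\subsection{Proof of Proposition \ref{algebra}}
By Lemma \ref{standard} it suffices to prove, for all $n$:
\begin{itemize}
\item[$S(n)$:] For every handlebody and normal form, the series of every configuration is admissible modulo degree $>n$.
\end{itemize}
Call a basic curve \emph{$n$-good} if its own series, with weight $y$, is admissible modulo $y^{n+1}$. The linear term of a basic curve lies in $\cI$, so $S(1)$ holds. Assume $S(n-1)$. Giving each curve its own variable and then specializing, we see that a configuration with weights in a monomial ideal $\mathfrak m$ is admissible modulo $\mathfrak m^n$.

We will rearrange parts of configurations by isotopies and crossing changes. Isotopies are ambient, and carry the other curves along. A crossing change is made along an arc that misses the other curves, in a thin neighborhood of this arc and of the boundaries of the two curves involved. It will only produce curves of higher degree than both. We can therefore put curves in position one degree at a time, and modulo any degree the process ends.

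\emph{Step 1: a commutator.} Let $A,B$ meet once on a punctured torus, with either sign. Define $\Theta$ by
\begin{equation}\label{eq:theta}
\sD(A;Y)\,\sD(B;Y')=\sD(B;Y')\,\Theta(Y,Y')\,\sD(A;Y),
\end{equation}
where $\sD(A;Y)=\Exp(-V_AY/z^2)$. For $Y=\sum y_i$ and $Y'=\sum y_j'$, the left side is a configuration of disks. Using \eqref{eq:pentagon}, move the $B$ disks to the top, the $A$ disks to the bottom, and all new disks to the middle. We find that $\Theta$ is the series of a configuration of disks with weights in the ideal $(y_iy'_j)$. Those of degree two have boundary isotopic to $A\#B$. In particular, $\Theta$ is admissible modulo terms of degree $\ge n$ in both alphabets.

\emph{Step 2: crossing two different curves.} A basic curve with a boundary component $A$ has series $\sD(A;Y)$, where $Y=\mp wz^{2g}\prod V_{K_i}$ and the product is over its other components. Substitute two such alphabets, with weights $w$ and $w'$, in \eqref{eq:theta}. Apply Lemma \ref{standard} to $\Theta$, in the union of the middle layer and of solid tori parallel to the other components. Modulo $(ww')^n$, this changes the crossing at the cost of new curves with weights divisible by $ww'$.

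\emph{Step 3: reduction to one curve.} We claim:
\begin{itemize}
\item[$(*)$] If all curves of a configuration have degree $\ge e$, and those of degree $e$ are $n$-good, then its series is admissible modulo degree $>ne$.
\end{itemize}
The errors in Step 2 have degree $\ge2ne$ and can be ignored. Suppose that the curves of degree $<j$ form a standard configuration in the lower half of $M$, as is vacuously true for $j=e$. By Step 2, move each of the other curves, including those produced on the way, to its own layer in the upper half. Each of them has admissible series modulo degree $>ne$, by hypothesis if its degree is $e$ and by $S(n-1)$ otherwise. Replace it by a standard configuration of its layer. Each curve of degree $j$ is now separately isotopic to a standard one. By Step 2 we move these into standard position in the lower half, producing only curves of degree $>j$. Induction on $j$ and Lemma \ref{standard} give $(*)$.

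It remains to show that every basic curve is $n$-good.

\emph{Step 4: a crossing within one curve.} Let $\Sigma'$ be obtained from a basic curve $\Sigma$ by a crossing change. Let $\Sigma_0$ be the smoothing, with the genus that lowers $\chi$ by one. Let $H$ be a neighborhood of $\partial\Sigma$ and the crossing. It is a union of solid tori and one handlebody of genus two. The latter is a thickened punctured torus or pair of pants, according as the crossing involves two components or one. Choose a normal form of $H$ in which $\Sigma'$ and $\Sigma_0$ are standard. We claim that $\Sigma$ is $n$-good in $H$.

Suppose first that the crossing is of $A$ over a different component $B$. Order the layers with $B$ on top and $A$ at the bottom. By Step 1 and $(*)$ with $e=2$, the series $\Theta$, and hence \eqref{eq:theta}, is admissible modulo degree $>2n$. The series of $\Sigma$ is the pairing of \eqref{eq:theta} with $\Exp(\pm yz^{2g-2}YY'\prod V_{K_i})$, and modulo $y^{n+1}$ only degrees $\le2n$ enter. Lemma \ref{gluing} gives the claim.

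Suppose next that the crossing is on a single component $K_+$. By Lemma \ref{self} and $(*)$, the disk on $K_+$ is $n$-good. By $(*)$ applied to parallel copies, $\sD(K_+;Y)$ is admissible modulo degree $>n$. Now substitute for $Y$ as in Step 2. The case of $K_-$ is the mirror image.

By the claim and Lemma \ref{standard}, the series of $\Sigma$ agrees modulo $y^{n+1}$ with that of a configuration in $H$ whose curves of degree one are $\Sigma'$ and, with some sign, $\Sigma_0$. Include $H$ in $M$ and apply $(*)$. We conclude that if $\Sigma'$ and $\Sigma_0$ are $n$-good in $M$, then so is $\Sigma$.

\emph{Step 5: conclusion.} Let $\mathcal K$ be the class of links such that all basic curves with that boundary are $n$-good. It contains the standard links, and has the crossing property of Lemma \ref{basis}$(a)$ by Step 4. It is closed under change of framing by the same argument, using Lemma \ref{standard} in a tubular neighborhood. For a split unknot we have $V=a-a^{-1}$, so a curve with such a component has the series of two parallel curves without it, as observed in \cite{Nak}. By $(*)$, $\mathcal K$ is closed under adding split unknots. So it contains all links, and $S(n)$ follows from $(*)$ with $e=1$. \qed

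\section{Integrality from wall-crossing (proof of Theorem \ref{main})}

\subsection{General strategy}\label{strategy}
As in \cite{IP}, we divide the curves of bounded area into clusters, each near an embedded curve $C$, and induct on the degree over $C$. Different clusters are linked in $L$, so their contributions do not simply multiply. But by Proposition \ref{algebra} the first failure of admissibility is additive, and defines an obstruction $o(C)$. We show that the total obstruction is conserved under deformations. Any bordered curve other than the disk can be born at a boundary crossing of a simpler curve, and so has no obstruction. A closed curve is treated by pushing it through $L$.

Let $\hSk(M)$ be the $z$-adic completion of the skein module over $\Q[a^{\pm1},z,\bigcirc]$, with $z$ then inverted. For a handlebody, Lemma \ref{basis}$(b)$ shows that $\Sk(M)$ embeds in it, by expanding $q^{1/2}=1+z/2+\cdots$.

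Fix an area bound $E$ and a compatible almost complex structure $J$. Let $U\subset X$ be an open set such that the curves in $U$ of area $\le E$ stay in a compact subset of $U$. The construction of \cite[Theorem 1.1]{bare} takes place near compact moduli spaces of stable maps. Applied to the target $(U,L\cap U)$, it gives a count $\sZ(U)$ with coefficients in $\hSk(L\cap U)$, modulo area $>E$. We use the following properties.

\begin{itemize}
\item[(Z1)] The count depends only on $U$ with its structures. It is unchanged if $U$ is shrunk without losing curves, and under deformations of $(\omega,J)$ that preserve areas and keep the curves in a compact subset. Changing the vector field and 4-chain multiplies $Q^\beta$ by $a^{\ell(\beta)}$, with $\ell$ linear.
\item[(Z2)] $\sZ(U\sqcup U')=\sZ(U)\otimes\sZ(U')$.
\item[(Z3)] Curves of least area need no perturbation: for generic $J$ each contributes $\pm a^jz^{-\chi}\partial C$. Suppose that such a curve $C_t$ is regular, and at $t=0$ has a transverse boundary crossing or passes transversely through $L$. Then the other nearby curves of bounded topology form a half open arc of embedded curves that smooth the node, so their signed number jumps by $\pm1$. In the second case, the exponent of $a$ for $C_t$ jumps by $\pm2$.
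\item[(Z4)] A toric brane in $\C^3$ bounds a single simple curve, which is a regular disk. For suitable choices its count is the one leg vertex $\exp(-\sum_dQ^d\sP_d/d[d])$. For $\mathcal O(-1)^{\oplus2}\to\C P^1$ with $L$ empty, the coefficient of $z^{-2}$ in $\log\sZ$ is $\pm(Q+Q^2/8+\cdots)$.
\end{itemize}

Property (Z1) is the invariance theorem of \cite{SoB,bare} for the target $U$; deformations of $\omega$ reduce to those of $J$ by Moser's argument. In (Z2), the space of maps is a product and one perturbs by a direct sum. These local forms are not spelled out in \cite[Theorem 1.1]{bare}. They are the forms in which the count is used in \cite{colored,ELS}, and we take them as part of the foundations. Property (Z3) is the wall-crossing analysis of \cite{SoB,ghost}. For (Z4) see \cite{unknot,ELS}, and \cite{AM} together with the comparison in \cite{bare} between closed bare counts and Gromov--Witten invariants.

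\subsection{Curves of bounded area}
Using a Grauert tube \cite{GS}, we take $J$ integrable on a thin neighborhood $\Omega$ of $L$, with $L$ the fixed locus of an antiholomorphic involution $\tau$. (If $L$ is not compact, we do this over a large compact set.) We vary $J$ only outside $\Omega$.

A \emph{simple curve} is a $J$-holomorphic map from a compact connected Riemann surface, with boundary on $L$, which on the interior is injective and misses $L$ except at finitely many points. We identify it with its image. A \emph{cycle} is a finite sum of simple curves with positive integer multiplicities.

\begin{lemma}\label{compactness}
The image of a stable map is a cycle. Let $J_k\to J$, and let $T_k$ be $J_k$-cycles of bounded area in a compact set. Then a subsequence converges to a $J$-cycle $T$, both as currents and in Hausdorff distance.

Suppose $T$ is a simple curve of multiplicity one. If it is embedded with interior off $L$, then the $T_k$ converge to it smoothly. If this fails only at one point of $L$, where $T\cup\tau T$ has an ordinary node, then the $T_k$ have bounded topology.
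\end{lemma}

\begin{proof}
In $X\setminus L$ we argue as in \cite{DIW}. By Federer--Fleming compactness a subsequence converges to a closed integral current $T$ calibrated by $\omega$. Such a current is locally a finite sum of $J$-holomorphic disks \cite{RT,DSS}.

In $\Omega$, the sum of $T_k$ and its reflection is a holomorphic chain, by Schwarz reflection. By Bishop's theorem \cite{Bis}, a subsequence of these converges to a holomorphic chain $\tilde T$. In particular no area concentrates on $L$. The involution $\tau$ lifts to the normalization of $\tilde T$. The preimage of $L$ there consists of the fixed circles of $\tau$ and of isolated points. The multiplicity of $T$ is locally constant off these circles. Cutting along them, we express $T$ as a finite sum of simple curves. The same description applies to the image of a stable map. Hausdorff convergence follows from monotonicity, applied to the doubles near $L$.

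Smooth convergence follows from Allard's theorem \cite{All}, again applied to the doubles near $L$. Near an ordinary node, a generic plane projection of the double of $T_k$ is two-sheeted over a disk, and its discriminant has two zeros. This bounds the topology.
\end{proof}

Call $J$ \emph{generic} if all simple curves are regular, embedded, pairwise disjoint, and meet $L$ only along their boundaries. There are then countably many, and we just call them curves. Call a path \emph{generic} if $J_t$ is generic for a dense set of $t$ including the ends, and has countably many simple curves for every $t$.

Both conditions are dense. No curve lies in $\overline\Omega$, which retracts to $L$. So every simple curve has injective points outside $\overline\Omega$, and the usual transversality arguments \cite{MS,SoB} apply with $J$ fixed on $\Omega$. For paths, apply them also to pairs of distinct simple curves. One parameter cannot fill a two dimensional cokernel, so at each $t$ at most one simple curve fails to be regular. This gives countability.

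A relatively compact open set $U$ is \emph{isolating} if every connected cycle of area $\le E$ in $\overline U$ lies in $U$. By Lemma \ref{compactness} this is an open condition on $J$, and $\sZ(U)$ is then defined. From now on all curves have area $\le E$.

\subsection{Clusters}

\begin{lemma}\label{clusters}
Let $J$ be generic and $U$ isolating. Choose a neighborhood $N_C\subset U$ of each curve $C$ in $U$. Then there are finitely many distinct curves $C_i$, disjoint isolating sets $U_i\subset N_{C_i}$ that contain all curves in $U$, and disjoint handlebodies $M_i$ with
\[
L\cap U_i\ \subset\ M_i\ \subset\ L\cap N_{C_i}.
\]
Any finite set of curves can be included among the $C_i$, with $C_i\subset U_i$.
\end{lemma}

\begin{proof}
By Lemma \ref{compactness}, the curves in $U$ form a compact metric space. It is countable, hence totally disconnected. Partition it into finitely many open and closed sets, each consisting of curves in one $N_{C_i}$, beginning with small neighborhoods of the given curves. The unions $Y_i$ of the curves in these sets are compact and disjoint.

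The set $Y_i\cap L$ is a countable union of smooth circles. So $L$ has an arbitrarily fine triangulation whose 1-skeleton misses it. Let $M_i$ be the union of the open triangles that meet $Y_i$ and the open tetrahedra whose closures meet $Y_i$. This is a handlebody. Take $U_i$ to be a small neighborhood of $Y_i$.
\end{proof}

For a curve $C$ we always take $N_C$ to be a tubular neighborhood. Then $L\cap N_C$ is a union of solid tori, and cycles in $N_C$ have a degree over $C$. By Lemma \ref{compactness} and regularity, we can take $N_C$ so small that $C$ is its only curve of degree one. Say that $C$ is \emph{$d$-integral} if, for $N_C$ small enough and every $U\subset N_C$ that is isolating through degree $d$, the count $\sZ(U)$ is admissible in $L\cap N_C$ through degree $d$. By (Z3), every curve is $1$-integral.

Suppose that a series $\sZ$ over $\hSk(M)$, with $M$ a handlebody, agrees with an admissible series $G$ in areas $<E$. Its \emph{obstruction} is the part of $\sZ-G$ of area $E$, with coefficients in $\hSk(M)/\cI(M)$. This does not depend on $G$, and it vanishes exactly when $\sZ$ is admissible through area $E$. It is additive under tensor products. By Proposition \ref{algebra}, it commutes with embeddings of handlebodies.

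\begin{lemma}\label{localization}
Let $J$ be generic, $U$ isolating, and $M\subset L$ a handlebody containing $L\cap U$. Suppose each curve $C$ in $U$ is $d$-integral whenever $d\,\omega(C)<E$. Then $\sZ(U)$ is admissible in $M$ in areas $<E$. For clusters $U_i$ as in Lemma \ref{clusters}, its obstruction is the sum of the images of the obstructions of the $\sZ(U_i)$, computed in the solid tori $L\cap N_{C_i}$.
\end{lemma}

\begin{proof}
By Lemma \ref{clusters}, only finitely many areas $E'\le E$ occur. We induct on $E'$, for all isolating subsets of $U$ and all handlebodies at once. Suppose admissibility is known in areas $<E'$. By (Z1) and (Z2), $\sZ(U)$ is the image of $\bigotimes\sZ(U_i)$ under $\bigsqcup M_i\to M$. So its obstruction in area $E'$ is the sum of the images of those of the $\sZ(U_i)$ in $M_i$. Each map $M_i\to M$ factors through $L\cap N_{C_i}$; these solid tori need not be disjoint. If $E'<E$, each term vanishes there by hypothesis. The same applies to isolating subsets of $U$.
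\end{proof}

\subsection{The obstruction of a curve}\label{obstruction}
In this subsection we fix $d\ge2$ and assume that all curves, in all targets, are $(d-1)$-integral.

A \emph{model} is a target $(N,L)$ such that $L$ is a handlebody and $H_2(N,L)=\Z$, with generator of positive area. We take $E$ to be the area of degree $d$. For generic $J$ and isolating $U\subset N$, Lemma \ref{localization} applies. There are finitely many curves of degree one in $U$, and we include them among the $C_i$. The other $C_i$ have degree at least two, so their clusters enter with degree at most $d/2$ and contribute nothing.

In the model $N_C$, it follows that the obstruction is zero if $U$ does not contain $C$. It takes the same value for any two sets $U$ that do, since we can use the same cluster around $C$ for both. Denote this value by $o(C)$. Thus $C$ is $d$-integral if and only if $o(C)=0$. In any model,
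\begin{equation}\label{eq:sum}
\text{obstruction of }\sZ(U)\ =\sum_{C\subset U,\ \deg C=1}o(C)\ \in\ \hSk(L)/\cI(L).
\end{equation}

\begin{lemma}\label{conservation}
Let $J_t$ be a generic path on a model, whose simple curves of degree one stay in a compact set. Then $\sum_{\deg C=1}o(C)$ is the same at both ends.
\end{lemma}

\begin{proof}
Let $\rho\colon N\to[0,\infty)$ be proper. For each $t$, the maxima of $\rho$ on $J_t$-cycles form a countable set. For large $r$ outside this set, $\{\rho<r\}$ contains all curves of degree one and is isolating at time $t$, hence at nearby times. By (Z1) and \eqref{eq:sum}, the sum takes the same value at all generic times near $t$.
\end{proof}

In particular, we can define $o(C)$ for a regular embedded curve with interior off $L$ and any $J$, by perturbing $J$. It is constant in families of such curves. We next let regularity fail.

\begin{lemma}\label{type}
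Along a path of embedded curves with interiors off $L$, the product $\sgn(C)\,o(C)$ is the same at all regular members. Whether $o(C)$ vanishes depends only on the genus and number of boundary components of $C$.
\end{lemma}

\begin{proof}
Consider first a path $(\omega_t,J_t)$ near a fixed curve $C$ that is holomorphic for all $t$. We adapt the isotopy argument of \cite{IP}. Changing the 1-jet of $J_t$ along $C$ changes the zeroth order term of the normal Cauchy--Riemann operator arbitrarily outside $\Omega$. By unique continuation, we can arrange that this operator is invertible except at finitely many times, where it has a one dimensional kernel and the crossing is transverse.

Let $t=0$ be such a time, and let $e$ and $\eta$ span the kernel and cokernel. Nearby curves of degree one are graphs of normal sections $\xi$, by Lemma \ref{compactness}. By Lyapunov--Schmidt reduction they are the zeros of one function $f(x,t)$, where $x$ is the coefficient of $e$ in $\xi$. We have $f(0,t)=0$, and at the origin $f_x=0$ and $f_{xt}\ne0$.

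Let $\phi\ge0$ be a bump function near a point of $C\setminus\overline\Omega$ where $e$ and $\eta$ are nonzero. Modify $J_t$ so as to add $(c+c'\langle\xi,e\rangle^2)\phi\eta$ to the equation for $\xi$, to leading order. When $c=0$ this affects neither $C$ nor its linearization, so it does not change $o(C)$ for $t\neq 0$. Fix $c'$ such that $f_{xx}\ne0$ at the origin. Since $f_c\ne0$, the zeros of $f(x,t,c)$ form a surface with coordinates $(x,t)$. The curve $f_x=0$ divides it into two connected regions of regular curves, of opposite signs, and $o$ is constant on each. Along $t=0$, one curve from each region is born as $c$ crosses $0$. By Lemma \ref{conservation} the two values of $o$ are opposite. The curve $C$ passes from one region to the other as $t$ crosses $0$. So $\sgn(C)\,o(C)$ does not change.

Each boundary circle of an embedded curve is real analytic. So it has holomorphic coordinates in $(\C/\Z)\times\C^2$ in which $L$ is the real locus and the curve is $\{\mathrm{Im}\,\zeta\ge0\}\times0$. Along a path of curves, choose such coordinates continuously and extend them to tubular neighborhoods. This reduces the first claim to the case just treated.

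Now let $C_0$ and $C_1$ have the same topological type. Choose boundary coordinates that respect the orientation of $L$ and give framings with $\epsilon=1$. They trivialize the normal bundles near the boundary. The relative Chern number is $-\chi$ in both cases, since the Maslov index is zero. So the identification near the boundary extends to a diffeomorphism of tubular neighborhoods, which preserves the spin structures. We take its derivative along the curve to be complex linear near the boundary, and elsewhere to match the symplectic normal bundles complex linearly. Rescale so that the areas agree. Then $(1-t)\omega_0+t\omega_1$ is symplectic near the curve, positive on it, and K\"ahler near $L$. Choose compatible $J_t$, constant near $L$, for which the curve is holomorphic. The first part of the proof and (Z1) give the second claim.
\end{proof}

\begin{lemma}\label{birth}
If $o$ vanishes for disks, then it vanishes for all curves.
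\end{lemma}

\begin{proof}
Every topological type is realized by the zero section $C$ of a Hermitian bundle of rank two with its coupling form. We take this to be flat K\"ahler near the boundary or, if $C$ is closed, near one point. We choose $J$ elsewhere to make $C$ regular.

\emph{Bordered curves.} We induct on $-\chi$. A surface of type $(g,h)$ other than the disk is obtained by attaching a band to one of type $(g,h-1)$ if $h\ge2$, and to one of type $(g-1,2)$ if $h=1$. Let $C$ have this simpler type. Near each foot of the band, $(N_C,L,C)$ is a polydisk in $(\C^3,\R^3)$ with the upper half of the first axis. Identify the two polydisks by the rotation that takes the first axis to the second and fixes the third, and extend the spin structure. This plumbing is a model $(N,L)$. It has a 4-chain, since $H^3(N)=0$. In it, $C$ is a regular curve with one boundary double point.

Choose a generic path $J_t$ near $J$ along which the continuation $C_t$ has a transverse boundary crossing at $t=0$. Shrink $N$ to a small regular neighborhood of $C_0$ that is isolating at $t=0$, as in the proof of Lemma \ref{conservation}, and restrict to small $t$. By Lemma \ref{compactness} and (Z3), the curves of degree one are $C_t$ and curves $C'$ of type $(g,h)$. The latter lie on one arc, and their signed number jumps by $\pm1$. By induction $o(C_t)=0$ for $t\neq0$. So Lemmas \ref{conservation} and \ref{type} show that the image of $o(C')$ in $\hSk(L)/\cI(L)$ is zero.

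Now $L$ is a handlebody like $H$ in Step 4 above, and $\partial C'$ is the smoothing. Its components are distinct knots $\gamma$ of a normal form. So the inclusion of a neighborhood of $\partial C'$ sends standard links to distinct standard links, and by Lemma \ref{basis} it is injective on $\hSk/\cI$. Hence $o(C')=0$, and Lemma \ref{type} extends this to all curves of type $(g,h)$.

\emph{Closed curves.} In the flat chart, write $C$ as the line $\{(\zeta,i\zeta,0)\}$. Let $L$ be the ball in which $\R^3$ meets a thin tubular neighborhood $N$. This is a model. Choose a generic path along which $C_t$ passes transversely through $L$, and shrink as before. The other curves of degree one are bordered, so they have no obstruction.

If we forget $L$, the curves $C_t$ form a regular family. So their obstruction is represented by a single series $b(z)\in\Q((z))$. With $L$ and its 4-chain restored, the obstructions on the two sides are $a^{dj}b(z)$ and $a^{d(j+2)}b(z)$ for some $j$, by (Z1) and (Z3). Lemma \ref{conservation} gives
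\[
a^{dj}(a^{2d}-1)\,b(z)\ \in\ \cI(L)=z^{-2}\Z[a^{\pm1},z^2].
\]
Comparing powers of $a$, we get $b(z)\in z^{-2}\Z[z^2]$. That is, $o(C)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first fix a sign. By (Z4), the count of the toric disk becomes the series of a basic disk after the substitution $Q\mapsto\kappa Q$, where $\kappa=\pm1$ is the value of $\epsilon$ on its framed boundary. We claim that $\kappa=1$.

Take $d=2$, and make the substitution $Q\mapsto\kappa Q$ in every model. Section \ref{obstruction} applies unchanged, since curves of degree two enter only through their linear terms, where signs do not affect admissibility. The obstruction of the toric disk now vanishes. By Lemmas \ref{type} and \ref{birth}, so does that of the sphere in (Z4). For the sphere, the coefficient of $Q^2z^{-2}$ in $\Log\sZ(\kappa Q)$ is $\pm(1-\kappa)/8$. This must be an integer, so $\kappa=1$.

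Thus the count of the toric disk is admissible in all degrees. By induction on $d$ and Lemmas \ref{type} and \ref{birth}, every curve is $d$-integral for every $d$.

Finally, take a generic $J$ on $X$ and an isolating set $U$ that contains all curves of area $\le E$. By Lemma \ref{clusters} we may assume that $L\cap U$ lies in a handlebody $M\subset L$. By Lemma \ref{localization}, $\sZ(U)$ is admissible in $M$ through area $E$. By Lemma \ref{standard}, it agrees through area $E$ with the series of a finite configuration in $M$. Its image in $\hSk(L)$ is $\sZ_{X,L}$. \qed

\end{document}
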